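\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.55cm,right=2.55cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\cH}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[2]{\langle\partial #1,\partial #2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Ricci currents and RCD structures]{Ricci currents, local regularization and RCD structures on normal complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that pluripotential and synthetic lower Ricci bounds are equivalent, with the same constant, for complete K\"ahler currents with locally bounded potentials. The underlying normal complex space need not be compact or $\mathbb Q$-Gorenstein, and the current need not be smooth anywhere. The resulting RCD space is non-collapsed and homeomorphic to the complex space, and an analytic subset of dimension $s$ has Hausdorff dimension exactly $2s$. A compact normal K\"ahler space carries such a structure in a given K\"ahler class if and only if its singularities are of klt type.
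\end{abstract}

\maketitle

\section{Introduction}

The papers \cite{Sz, GS, CCHSTT, FGS, GSS1} show that many singular K\"ahler metrics on compact varieties define RCD spaces. Their common method is to approximate the metric on a resolution of singularities while keeping an integral bound for the curvature, such as the Calabi energy in the work of Guo--Song \cite{GS}. This method is global. In this paper we give a local approach, which removes the assumptions on the variety and on the regularity of the metric.

Let $X$ be a connected normal complex space of dimension $n$ with regular part $X^\circ$. Let $\omega$ be a closed positive $(1,1)$-current with locally bounded potentials, that is, locally $\omega=\ddbar\varphi$ with $\varphi$ bounded and plurisubharmonic (psh). We write $m=\omega^n/n!$ for its Bedford--Taylor volume measure. We call $\omega$ a \emph{K\"ahler current} if locally $\omega\geq c\theta$, where $c>0$ and $\theta$ is the Euclidean metric of a local embedding.

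\begin{definition}\label{def:ric}
For $\lambda\in\mathbb R$, we write $\ric(\omega)\geq\lambda\omega$ if on each small coordinate ball in $X^\circ$ we have $m=e^{-\lambda\varphi-\psi}dV$ with $\psi$ psh, where $dV$ is the Euclidean volume.
\end{definition}

No condition is imposed at the singular points of $X$, and $\psi$ may equal $-\infty$ on a dense set. We say that $\omega$ is a \emph{measurable K\"ahler metric} if on $X^\circ$ it has $L^1_\loc$ coefficients $g_{j\bar k}$, positive definite almost everywhere, and its pointwise powers agree with its Bedford--Taylor powers. A K\"ahler current with $\ric(\omega)\geq\lambda\omega$ always has this property (Proposition \ref{prop:reg}). For real functions we then set
$$\Delta u=g^{j\bar k}u_{j\bar k},\qquad \ip uv=\mathrm{Re}\,(g^{j\bar k}u_jv_{\bar k}).$$
Thus the Riemannian Laplacian is $2\Delta$ and $|\nabla u|^2=2|\partial u|^2$. The intrinsic distance is
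\begin{equation}\label{eq:dist}
d_\omega(x,y)=\sup\left\{u(x)-u(y):~u\in C(X)\cap W^{1,2}_\loc(X^\circ),~2|\partial u|^2\leq1\right\}.
\end{equation}

Guo--Song \cite{GS} proposed that a Ricci lower bound in the sense of currents should be equivalent to a synthetic one. They asked in particular whether the associated metric space is homeomorphic to $X$ and satisfies the Sobolev inequality with the optimal exponent. For compact $X$ with log terminal singularities, the RCD property is known in the following cases.
\begin{enumerate}
\item $X$ has a resolution with relatively nef or relatively effective anti-canonical divisor \cite{Sz, GS, FGS}, or $n=3$ \cite{FGS}, under assumptions on the class and the volume density of $\omega$.
\smallskip
\item $\omega$ lies in a K\"ahler class, is smooth on $X^\circ$ and has $L^p$ volume density for some $p>1$. This is the recent theorem of Guo--Song--Sturm \cite{GSS1}, who replace the Calabi energy by an $L\log L$ bound for the negative part of the Ricci curvature. Building on \cite{GSS2, GSS3}, they also treat non-smooth currents with quasi-psh negative logarithmic density, with a curvature constant depending on the data.
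\smallskip
\item $\omega$ is a conical K\"ahler--Einstein metric on a simple normal crossing pair \cite{dBS}, or a twisted K\"ahler--Einstein metric on a projective klt pair \cite{FS}.
\end{enumerate}

To state an equivalence, we must say when an RCD structure belongs to $\omega$.

\begin{definition}\label{def:rcd}
We say that $\omega$ induces an $\RCD(\lambda,2n)$ structure on $X$ if
\begin{enumerate}
\item $\omega$ is a measurable K\"ahler metric and $d_\omega$ is a complete distance inducing the topology of $X$,
\item $(X,d_\omega,m)$ is an $\RCD(\lambda,2n)$ space,
\item $C_c^\infty(X^\circ)$ is a dense subspace of $W^{1,2}(X,d_\omega,m)$, on which the minimal weak upper gradient equals $\sqrt2|\partial u|$.
\end{enumerate}
\end{definition}

The following is our main result.

\begin{theorem}\label{thm:main1}
Let $X$ be a connected normal complex space of dimension $n$, and let $\omega$ be a closed positive $(1,1)$-current on $X$ with locally bounded potentials. For every $\lambda\in\mathbb R$ the following are equivalent.
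\begin{enumerate}
\item $\omega$ is a K\"ahler current, $\ric(\omega)\geq\lambda\omega$, and $d_\omega$ is complete.
\smallskip
\item $\omega$ induces an $\RCD(\lambda,2n)$ structure on $X$.
\end{enumerate}
When they hold, $(X,d_\omega,m)$ is non-collapsed.
\end{theorem}

Our second result does not need completeness, so it applies to germs. We say that $X$ is of \emph{klt type} if every point has a neighborhood $U$ with an effective $\mathbb Q$-divisor $D$ such that $(U,D)$ is klt.

\begin{theorem}\label{thm:main2}
Let $\omega$ be a K\"ahler current with locally bounded potentials on a connected normal complex space $X$. If $\ric(\omega)\geq\lambda\omega$, then the following hold.
\begin{enumerate}
\item $X$ is of klt type.
\smallskip
\item $d_\omega$ is a finite distance inducing the topology of $X$. If $\omega$ is a continuous K\"ahler metric outside a proper analytic subset, then $d_\omega$ extends its Riemannian distance.
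\smallskip
\item Every nonempty analytic subset $S\subset X$ has Hausdorff dimension $2\dim_{\mathbb C}S$ with respect to $d_\omega$. In particular, $X\setminus X^\circ$ has Hausdorff dimension at most $2n-4$.
\end{enumerate}
\end{theorem}

In \cite[Theorem 1.3]{GS} and \cite[Corollary 1.1]{GSS1}, the metric singular set is identified with $X\setminus X^\circ$ and its dimension is bounded by $2n-3$. The bound $2n-4$ is obtained there under a two-sided Ricci bound. Part (3) gives the exact dimension under the lower bound alone.

Neither hypothesis on $\omega$ can be dropped from Theorem \ref{thm:main2}. The Poincar\'e cusp on a disc is a K\"ahler current with Ricci current bounded below, but its potential is unbounded and the origin is at infinite distance. The Pogorelov type potential $(1+|z_1|^2)|z_2|$ on $\mathbb C^2$ (cf.\ \cite{Bl}) has constant Monge--Amp\`ere density, so its Ricci current vanishes. Its metric is the pullback of the flat metric of $\mathbb C^2/\{\pm1\}$ by $(\sqrt{z_2},z_1\sqrt{z_2})$, which contracts the line $z_2=0$. In a K\"ahler class on a compact space, such a degeneration cannot occur.

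\begin{theorem}\label{thm:main3}
Let $X$ be a compact connected normal K\"ahler space with a smooth K\"ahler metric $\theta_X$.
\begin{enumerate}
\item If $\omega=\theta_X+\ddbar\varphi\geq0$ with $\varphi$ bounded, and $\ric(\omega)\geq\lambda\omega$, then $\omega\geq c\theta_X$ for some $c>0$. Hence $(X,d_\omega,m)$ is a compact non-collapsed $\RCD(\lambda,2n)$ space homeomorphic to $X$.
\smallskip
\item Such a current exists for some $\lambda$ if and only if $X$ is of klt type.
\end{enumerate}
\end{theorem}

Thus the regularization hypothesis of \cite[Theorem 1.2]{GS} is unnecessary, and the two questions above have positive answers on every compact normal K\"ahler space. We do not address the H\"older comparison of distances in \cite{GSS1, GSS3}. Nor do we identify the metric regular set, which in our generality can be smaller than $X^\circ$, as conical metrics show.

The proofs have three main ingredients. The first is a local smoothing of $\omega$ whose Ricci error tends to zero as a quadratic form. It combines the complete metrics of Cheng--Yau \cite{CY} with an equation of the type used by Berman \cite{Be}. The second is a separation of points by holomorphic peak functions. This idea goes back to \cite{DS}, but we use no tangent cones and no RCD theory for it. The third is a Hessian estimate across $X\setminus X^\circ$. As in \cite{GSS1}, it uses the logarithm of the gradient, but here no curvature bound on a resolution is involved.

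In Sections \ref{sec:reg}--\ref{sec:rcd}, $\omega$ satisfies the assumptions of Theorem \ref{thm:main2}. Integrals are taken with respect to $m$ unless another measure is shown. Smooth functions on $X$ are local restrictions of ambient smooth functions.

\section{Local regularization}\label{sec:reg}

Let $W\subset X^\circ$ be a Stein open set, and let $z:W\to\mathbb C^N$ be a holomorphic map whose first $n$ components are local coordinates at every point. Put $\theta=\ddbar|z|^2$ and $dV=\prod_{j\leq n}i\,dz_j\wedge d\bar z_j$. Suppose that $\omega=\ddbar\varphi\geq c\theta$ on $W$ with $\varphi$ bounded. Then $m=e^{-\lambda\varphi-\psi}dV$ with $\psi$ psh on $W$. The following is the main result of this section.

\begin{prop}\label{prop:reg}
For every open $\Omega\Subset W$ there are smooth K\"ahler metrics $\omega_k=\ddbar\varphi_k$ near $\overline\Omega$, with volume measures $m_k$, which satisfy the following on $\Omega$.
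\begin{enumerate}
\item $\varphi_k\to\varphi$ uniformly, $\omega_k\to\omega$ almost everywhere, $\omega_k\geq\frac c{4n}\theta$ and $m_k\leq2m$.
\item $\ric(\omega_k)\geq(\lambda-V_k)\omega_k$ with $V_k\geq0$. There are $\epsilon_k\to0$ such that, for all Lipschitz $\zeta$ with compact support in $\Omega$,
\begin{equation}\label{eq:form}
\int V_k\zeta^2dm_k\leq\epsilon_k\int\left(\zeta^2+|\partial\zeta|^2_{\omega_k}\right)dm_k.
\end{equation}
\end{enumerate}
Moreover, $\omega$ is a measurable K\"ahler metric.
\end{prop}

\begin{proof}
A superscript $\delta$ denotes the standard convolution at scale $\delta$ in the local coordinates.

\smallskip
\noindent\emph{Step 1: $\varphi$ is continuous.} By the openness theorem \cite{GZ}, $e^{-\psi}$ is locally in $L^p$ for some $p>1$. On a small ball, choose a smooth psh function $b\geq0$ which vanishes on the half ball and exceeds $\operatorname{osc}\varphi$ near the boundary. Since $\omega\geq c\theta$, the measure $(\omega+\ddbar b)^n\leq C\omega^n$ has $L^p$ density. Also $\varphi^\delta\leq\varphi+b$ near the boundary. The stability estimate \cite[Theorem 1.1]{GKZ} therefore gives, for some $a>0$,
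$$\sup(\varphi^\delta-\varphi-b)\leq C\|(\varphi^\delta-\varphi-b)_+\|_{L^1}^a\to0.$$
So $\varphi^\delta\to\varphi$ locally uniformly.

\smallskip
\noindent\emph{Step 2: the approximating equation.} Choose smooth strictly pseudoconvex domains with $\Omega\Subset\Omega_1\Subset\Omega_2\Subset W$. For large $\beta\geq2|\lambda|$, let $w=(\beta+\lambda)\varphi+\psi$. This function is psh and $m=e^{\beta\varphi-w}dV$. By \cite{CY}, there is a smooth strictly psh solution of
\begin{equation}\label{eq:CY}
\det (u_\delta)_{j\bar k}=e^{\beta u_\delta-w^\delta}\quad\text{on }\Omega_2 .
\end{equation}
If $r_2$ is a strictly psh defining function of $\Omega_2$, then $u_\delta+\frac{n+1}\beta\log(-r_2)$ is bounded. The metric $\omega'=\ddbar u_\delta$ has bounded curvature and is comparable to the complete metric $-\ddbar\log(-r_2)$.

Put $\omega^\delta=\ddbar\varphi^\delta$, so that $\omega^\delta\geq\frac c2\theta$ for small $\delta$. Then
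\begin{equation}\label{eq:ricapp}
\ric(\omega')=-\beta\omega'+\ddbar w^\delta\geq-\beta\omega'+(\beta+\lambda)\omega^\delta.
\end{equation}
Bochner's formula for $S=\tr_{\omega'}\theta=\sum_a|dz_a|^2_{\omega'}$ gives $\Delta_{\omega'}S\geq-\beta S+\frac{\beta c}{4n}S^2$. Since $S\to0$ at $\partial\Omega_2$, the maximum principle yields $\omega'\geq\frac c{4n}\theta$.

\smallskip
\noindent\emph{Step 3: comparison of potentials.} The mixed Monge--Amp\`ere inequality \cite{K2} gives $a^{j\bar k}\varphi_{j\bar k}\geq ne^{(\beta\varphi-w)/n}$ for every constant positive matrix $(a^{j\bar k})$ of determinant one. We convolve, apply Jensen's inequality and minimize over the matrix. This gives
\begin{equation}\label{eq:subsol}
\det\varphi^\delta_{j\bar k}\geq e^{\beta\varphi^\delta-w^\delta}.
\end{equation}
Hence $u_\delta\geq\varphi^\delta\geq\varphi$ by the maximum principle. As $\delta$ decreases, so does $w^\delta$, and so does $u_\delta$ by the Omori--Yau maximum principle. The limit $u_0$ is locally bounded and psh, and it satisfies $(\ddbar u_0)^n=e^{\beta(u_0-\varphi)}\omega^n$.

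Let $r_1$ be a strictly psh defining function of $\Omega_1$, and put $b=K\beta^{-5}(-r_1)^{-8}$. Then $0\leq\ddbar b\leq CK^{-1/4}(\beta b)^{5/4}\omega$. We fix $K$ large, independently of $\beta$, so that $\omega+\ddbar b\leq e^{\beta b/n}\omega$. On the set $\{u_0>\varphi+b\}\Subset\Omega_1$, the Monge--Amp\`ere density of $u_0$ strictly exceeds that of $\varphi+b$. By the comparison principle this set has measure zero, so it is empty. Thus $u_0-\varphi\leq C\beta^{-5}$ on $\overline\Omega$. By Step 1 and Dini's argument, for large $\beta$ and $\delta\leq\delta(\beta)$ we have
$$0\leq t:=u_\delta-\varphi^\delta\leq\beta^{-4}\quad\text{on }\overline\Omega.$$

\smallskip
\noindent\emph{Step 4: the curvature error.} Let $a_1,\dots,a_n$ be the eigenvalues of $\omega^\delta$ with respect to $\omega'$. By \eqref{eq:CY} and \eqref{eq:subsol},
$$0\leq E:=\sum_j(a_j-1-\log a_j)\leq\beta t-\Delta_{\omega'}t.$$
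For any positive smooth function $p$, integration by parts gives
\begin{equation}\label{eq:hardy}
\int\frac{-\Delta p}p\,\zeta^2\leq\int|\partial\zeta|^2.
\end{equation}
We apply this for the metric $\omega'$, with volume $m'$, to $p=t+\beta^{-4}\leq2\beta^{-4}$. We obtain
\begin{equation}\label{eq:E}
\int E\zeta^2dm'\leq2\beta^{-3}\int\left(\zeta^2+|\partial\zeta|^2_{\omega'}\right)dm'.
\end{equation}
Since $(1-a)_+^2\leq2(a-1-\log a)$, inequality \eqref{eq:ricapp} gives $\ric(\omega')\geq(\lambda-V)\omega'$ with $V=2\beta\sqrt{2E}$. By \eqref{eq:E} and the Cauchy--Schwarz inequality, \eqref{eq:form} holds with the constant $4\beta^{-1/2}$.

Now let $\beta\to\infty$, and let $\delta\to0$ sufficiently fast. Then $m'=e^{\beta t-\lambda\varphi^\delta-\psi^\delta}dV\leq2m$. By \eqref{eq:E}, each $a_j\to1$ locally in measure, while $\omega^\delta\to\omega$ almost everywhere. So $\omega'\to\omega$ almost everywhere along a subsequence. This proves (1) and (2).

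By (1), the coefficients of every power of $\omega_k$ are bounded by $Ce^{-\psi}$. These powers therefore converge in $L^1$ to the pointwise powers of $\omega$. They also converge weakly to the Bedford--Taylor powers, which proves the last assertion.
\end{proof}

\section{Volume measures and Sobolev inequalities}\label{sec:sob}

By a \emph{chart} we mean a small neighborhood $U=X\cap\{|z|<R\}$ of a point in a local embedding in $\mathbb C^N$. All data are defined near $\overline U$, and $\omega=\ddbar\varphi\geq c\theta$ there. We choose $z$ so that the projection to the first $n$ coordinates is finite. Let $h$ be a holomorphic function with nowhere dense zero set which vanishes on the singular set and on the ramification locus. Then $U^\circ=U\setminus\{h=0\}$ is a set $W$ as in Section \ref{sec:reg}. On it we write
\begin{equation}\label{eq:v}
m=e^{-\lambda\varphi-v}dV.
\end{equation}
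In a coordinate ball of $X^\circ$ we have $v=\psi+\log|J|^2$, where $J$ is the Jacobian of the projection. So $v$ is psh on $U\cap X^\circ$, and by normality it extends to a psh function on $U$.

The first lemma proves part (1) of Theorem \ref{thm:main2}. Its proof is a variant of Demailly's Bergman kernel approximation. See \cite{HS} for related results on K\"ahler--Einstein metrics.

\begin{lemma}\label{lem:klt}
After shrinking $U$, we have $e^{-v}\in L^p(U,dV)$ for some $p>1$. There are also an integer $l\geq2$ and a holomorphic section $\tau$ of $-lK_X$ on $U\cap X^\circ$ such that the measure $\mu=|\tau|^{-2/l}$ has finite mass. In particular, $(U,\frac1l\operatorname{div}\tau)$ is klt.
\end{lemma}

\begin{proof}
The strong openness theorem \cite{GZ} states that if $|F|^2e^{-v}$ is locally integrable on a manifold, with $F$ holomorphic and $v$ psh, then locally so is $|F|^2e^{-pv}$ for some $p>1$. Since $m$ is locally finite, the first claim follows by applying this on a resolution.

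Choose $l\geq2$ with $1+1/l\leq p$. Let $\{s_j\}$ be an orthonormal basis of the holomorphic functions in $L^2(U^\circ,e^{-(l+1)v}dV)$. Ohsawa--Takegoshi extension \cite{OT} from the fibers of the projection gives $\mathcal B:=\sum|s_j|^2\geq ce^{(l+1)v}$. Hence $\int\mathcal B^{-1/l}dV<\infty$.

Let $\xi_j$ be independent standard complex Gaussians. The series $s=\sum\xi_js_j$ converges almost surely in $L^2_\loc(U^\circ)$, and the expectation of $|s|^{-2/l}$ at each point is $\Gamma(1-1/l)\mathcal B^{-1/l}$. By Fubini's theorem, $|s|^{-2/l}dV$ almost surely has finite mass.

Put $\tau=s\,(dz_1\wedge\dots\wedge dz_n)^{-l}$. In a coordinate ball of $X^\circ$, the measure $|s_j|^2e^{-(l+1)v}dV$ has density $|s_j/J^l|^2e^{-(l+1)\psi}$, and $\psi$ is bounded above. Thus the functions $s_j/J^l$ extend holomorphically across $\{h=0\}$, and $\sum|s_j/J^l|^2$ is locally bounded. So $\tau$ is almost surely holomorphic on $U\cap X^\circ$. Finally, $\mu$ is an adapted measure for the pair, and its finiteness is equivalent to the klt condition \cite[Section 6]{EGZ}.
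\end{proof}

We shrink $U$ once more, so that $s$ is holomorphic near $\overline U$. Then $\mu=|s|^{-2/l}dV\geq c\,dV$. Also, $\mu$ has density locally bounded below in every coordinate ball of $U\cap X^\circ$. Therefore holomorphic functions in $L^2(U^\circ,\mu)$ extend to $U\cap X^\circ$, and then to $U$.

Let $\cH_\loc$ be the space of $u\in W^{1,2}_\loc(X^\circ)$ such that $u$ and $|\partial u|$ are in $L^2(m)$ on compact subsets of $X$. We use the same notation on open subsets. Let $\cH$ be the subspace where $\int_X(u^2+|\partial u|^2)$ is finite. Since $\omega\geq c\theta$, this norm locally dominates the Euclidean $W^{1,2}$ norm on $X^\circ$. For the same reason, $|\partial\eta|$ and $|\ddbar\eta|$ are locally bounded for every smooth $\eta$ on $X$.

We fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Given $\sigma\leq-1$, we write $\chi_T=\chi(\sigma/T)$.

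\begin{lemma}\label{lem:dense}
Bounded psh functions lie in $\cH_\loc$. If $\sigma\leq-1$ is psh, then $|\partial\chi_T|\to0$ in $L^2_\loc$ as $T\to\infty$. Every $u\in\cH$ with compact support in $U$ is a limit in $\cH$ of functions in $C_c^\infty(U^\circ)$.
\end{lemma}

\begin{proof}
If $\sigma$ is smooth, then $\Delta(-\log(-\sigma))\geq|\partial\sigma|^2/\sigma^2$. The current $\omega^{n-1}$ is closed and puts no mass on proper analytic subsets. Integration by parts against a smooth cut-off function $\eta$ gives
\begin{equation}\label{eq:cacc}
\int\eta^2\frac{|\partial\sigma|^2}{\sigma^2}\leq4\int|\partial\eta|^2.
\end{equation}
A general $\sigma$ is locally a decreasing limit of smooth psh functions $\sigma_j$, and \eqref{eq:cacc} passes to the limit. This proves the first assertion. The second follows because $|\partial\chi_T|\leq C1_{\{\sigma\leq-T\}}|\partial\sigma|/|\sigma|$.

For the third, we may assume that $u$ is bounded. Take $\sigma=v+\log|h|^2-C$. Then $u\chi_T\to u$ in $\cH$. On $\{\sigma\geq-2T\}$ both $|h|$ and $e^v$ are bounded below by positive constants. By \eqref{eq:v} and $\omega\geq c\theta$, the metric $\omega$ is comparable to $\theta$ on this set.

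Choose uniformly bounded $u_i\in C_c^\infty(U^\circ)$ which converge to $u$, almost everywhere and in the Euclidean $W^{1,2}$ norm, near $\operatorname{supp}u\cap\{\sigma\geq-2T\}$. This is done by mollifying a cut-off of $u$. Then $u_i\chi_T\to u\chi_T$ in $\cH$. Each $u_i\chi_T$ is a weak limit of the smooth functions $u_i\chi(\sigma_j/T)$, so it lies in the closure of $C_c^\infty(U^\circ)$.
\end{proof}

If $u$ is bounded or nonnegative, the approximations can be chosen likewise. Let $u\in\cH_\loc$ and $F\in L^1_\loc(X)$. We say that $\Delta u\geq F$ \emph{weakly} if $-\int\ip u\zeta\geq\int F\zeta$ for all bounded, compactly supported $0\leq\zeta\in\cH$. By Lemma \ref{lem:dense}, this is equivalent to
\begin{equation}\label{eq:distr}
\int u\Delta\zeta\geq\int F\zeta\qquad\text{for all }0\leq\zeta\in C_c^\infty(X^\circ).
\end{equation}
In particular, $\Delta\varphi=n$ weakly.

The next lemma is a local form of the auxiliary Monge--Amp\`ere argument of \cite{GPSS}.

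\begin{lemma}\label{lem:sob}
There is $\kappa>1$ such that $\|u\|_{L^{2\kappa}}\leq C\|\partial u\|_{L^2}$ for all $u\in\cH$ with compact support in $U$.

Consequently, for each $U'\Subset U$ there are $C,\gamma>0$ with the following property. Suppose that $\rho\in W^{1,2}_\loc(U\cap X^\circ)$ satisfies $|\partial\rho|\leq1$, and that $0\leq w\in\cH_\loc(U)$ satisfies $\Delta w\geq-kw$ weakly, with $k\geq0$. Then for $0<r\leq1$,
\begin{equation}\label{eq:mv}
\esssup_{U'\cap\{\rho<r/2\}}w^2\leq C(k+r^{-2})^\gamma\int_{U\cap\{\rho<r\}}w^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $u\not\equiv0$ be Lipschitz for $\theta$, with compact support in $U^\circ$, and let $D=\{u\neq0\}$. Let $F$ be the density of the push-forward of $1_Dm$ to a ball in $\mathbb C^n$. Fix $1<p'<p$. Lemma \ref{lem:klt} and H\"older's inequality give $\|F\|_{L^{p'}}\leq Cm(D)^{na}$ for some $a\in(0,1)$.

Take smooth positive $F_j\to F$ in $L^{p'}$ and almost everywhere. On the ball, solve $\det(\sigma_j)_{i\bar k}=F_j$ with zero boundary values \cite{CKNS}. Ko\l odziej's estimate $\|\sigma_j\|_\infty\leq C\|F_j\|_{L^{p'}}^{1/n}$ \cite{K1} gives $-\epsilon\leq\sigma_j\leq0$ with $\epsilon=Cm(D)^a$. We pull $\sigma_j$ back to $U$. Then $\Delta\sigma_j\geq0$, and $\liminf\Delta\sigma_j\geq n$ almost everywhere on $D$ by the arithmetic-geometric mean inequality. By \eqref{eq:hardy} for the function $\epsilon-\sigma_j$ and Fatou's lemma,
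$$\int u^2\leq Cm(\{u\neq0\})^a\int|\partial u|^2.$$
By truncation, this Faber--Krahn inequality implies the Sobolev inequality with $\kappa=1/(1-a)$ \cite{BCLS}. Lemma \ref{lem:dense} extends it to $\cH$. Estimate \eqref{eq:mv} follows by Moser iteration, using products of smooth cut-off functions and Lipschitz functions of $\rho$.
\end{proof}

Taking $w=1$, we obtain
\begin{equation}\label{eq:vol}
m(U'\cap\{\rho<r/2\})>0\quad\Longrightarrow\quad m(U\cap\{\rho<r\})\geq cr^{2\gamma}.
\end{equation}

\section{Peak functions and the proof of Theorem \ref{thm:main2}}\label{sec:top}

We use H\"ormander's estimate in the following form \cite[Th\'eor\`eme 5.1]{D1}. Let $\Phi$ be psh on $U^\circ$ with $\ddbar\Phi\geq\Theta$, where $\Theta$ is a positive definite form with $L^1_\loc$ coefficients. For every $\bar\partial$-closed $(0,1)$-form $\alpha\in L^2_\loc$, there is a solution of $\bar\partial w=\alpha$ with
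$$\int|w|^2e^{-\Phi}dV\leq\int|\alpha|^2_\Theta e^{-\Phi}dV,$$
provided the right side is finite. For $k\geq1$ and $E\subset U$, we write
$$\|f\|^2_{k,E}=\int_E|f|^2e^{-k\varphi}d\mu,\qquad\|f\|_k=\|f\|_{k,U},\qquad|f|_k=|f|e^{-k\varphi/2}.$$
We begin with three lemmas on these norms.

\begin{lemma}\label{lem:point}
Let $U'$, $\rho$ and $r$ be as in Lemma \ref{lem:sob}, and let $k\geq r^{-2}$. Suppose that every neighborhood of $x\in U'$ meets $\{\rho<r/2\}$ in positive measure. Then $|f|_k(x)\leq Ck^C\|f\|_{k,\{\rho<r\}}$ for all holomorphic $f$ on $U$.
\end{lemma}

\begin{proof}
Let $\epsilon=1-1/p$. For $\delta>0$, the function $w=((|f|^2+\delta)e^{-k\varphi})^{\epsilon/2}$ satisfies $\Delta w\geq-nkw$. Since $\varphi$ is upper semicontinuous, the left side of \eqref{eq:mv} is at least $|f|_k(x)^{2\epsilon}$. By H\"older's inequality and Lemma \ref{lem:klt},
$$\int_Ew^2\leq C\left(\int_E(|f|^2+\delta)e^{-k\varphi}dV\right)^\epsilon.$$
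Now use $dV\leq C\mu$ and let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:peak}
For every $x\in U$ there is $C_x$ with the following property. For all $k\geq1$ there is a holomorphic $f$ on $U$ with $|f|_k(x)=1$ and $\|f\|_k^2\leq C_xk^{n+3}$.
\end{lemma}

\begin{proof}
We first prove an estimate in one variable. Let $u$ be subharmonic near the closed unit disc, with $|u|\leq L$ and $L\geq1$. We claim that
\begin{equation}\label{eq:circle}
\int_0^{2\pi}e^{-ku(re^{i\vartheta})}d\vartheta\leq Ce^{-ku(0)}\qquad\text{if }r\leq e^{-8kL}.
\end{equation}
By Jensen's formula, the Riesz measure $\nu$ of $u$ on the disc of radius $\sqrt r$ has mass at most $4L/\log(1/r)\leq1/(2k)$. The Poisson--Jensen formula on this disc gives, for $|y|=r$,
$$u(0)-u(y)\leq CL\sqrt r+\int\log\left(2+\frac{2r}{|y-y'|}\right)d\nu(y').$$
By convexity, $e^{k(u(0)-u(y))}$ is at most $C$ times the $\nu$-average of $(2+2r/|y-y'|)^{1/2}$. The mean of the latter function over $|y|=r$ is bounded independently of $y'$ and $r$. This proves \eqref{eq:circle}.

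Normalize $\varphi(x)=0$, and let $G=\log|z-z(x)|^2-C\leq-1$. Take a log resolution on which $\mu$ and $G$ have monomial singularities. The fiber over $x$ is covered by finitely many unit polydiscs, centered on it, in which
$$\mu\asymp\prod_je^{-b_jt_j}dt_jd\vartheta_j,\qquad G=-\sum_jc_jt_j+O(1),\qquad y_j=e^{-t_j/2+i\vartheta_j}.$$
Here $c_j\geq0$, and $b_j>0$ because $\mu$ is finite. Let $a$ be the least of all the ratios $b_j/c_j$ with $c_j>0$. Then $e^{-aG}\mu$ has infinite mass near $x$, and $b_j-ac_j\geq0$ for all $j$.

Let $T=C_1k$ with $C_1$ large, and let $\Sigma=\{-T-2\leq G\leq-T-1\}$. At each point of $\Sigma$, some $j$ with $c_j>0$ has $t_j\geq T/C$. The divisor $\{y_j=0\}$ lies over $x$, so $\varphi$ vanishes on it. We apply \eqref{eq:circle} in the variable $y_j$ and then integrate in the remaining variables. Those with $c_i>0$ satisfy $t_i\leq CT$, and the others carry integrable weights. Hence
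$$\int_\Sigma e^{-k\varphi-aG}d\mu\leq CT^n.$$

Let $\xi=1-\chi(G+T)$. We solve $\bar\partial w=\bar\partial\xi$ with the weight
$$\Phi=k\varphi+aG-\log(-G)+\tfrac1l\log|s|^2,\qquad\ddbar\Phi\geq k\omega+G^{-2}i\partial G\wedge\bar\partial G.$$
This gives $\int|w|^2e^{-k\varphi-aG}d\mu\leq CT^{n+3}$. The function $f=\xi-w$ is holomorphic on $U^\circ$ and lies in $L^2(\mu)$, so it extends to $U$. Near $x$ we have $w=1-f$, and the integrability forces $f(x)=1$. Finally, $\|\xi\|_k^2\leq Ce^{Ck-aT/2}\leq C$ if $C_1$ is large.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $\rho_1,\rho_2$ be as in Lemma \ref{lem:sob}, with $\{\rho_1<2r\}\cap\{\rho_2<2r\}=\emptyset$. Let $j\geq1$ be an integer with $r\sqrt k\geq4j$. For every holomorphic $f\in L^2(U,\mu)$ there is a holomorphic $f'$ on $U$ with $\|f'\|_k\leq4\|f\|_k$ and
$$\|f'-f\|_{k,\{\rho_1<r\}}+\|f'\|_{k,\{\rho_2<r\}}\leq\left(\frac{2j}{r\sqrt k}\right)^j\|f\|_k.$$
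\end{lemma}

\begin{proof}
Put $r_i=2r-ir/j$ and $f_0=0$. Given a holomorphic $f_i$, let
$$e_i=\|f_i-f\|_{k,\{\rho_1<r_i\}}+\|f_i\|_{k,\{\rho_2<r_i\}}.$$
Let $\xi$ be the piecewise linear function equal to $1$ below $r_{i+1}$ and $0$ above $r_i$. Set $F=\xi(\rho_1)(f_i-f)+\xi(\rho_2)f_i$. H\"ormander's estimate with $\Theta=k\omega$ solves $\bar\partial w=\bar\partial F$ with $\|w\|_k\leq je_i/(r\sqrt k)$.

The function $f_{i+1}=f_i-F+w$ is holomorphic on $U$. It equals $f+w$ on $\{\rho_1<r_{i+1}\}$ and $w$ on $\{\rho_2<r_{i+1}\}$. Hence $e_{i+1}\leq2je_i/(r\sqrt k)\leq e_i/2$ and $\|f_{i+1}-f_i\|_k\leq2e_i$. Since $e_0\leq\|f\|_k$, we can take $f'=f_j$.
\end{proof}

\begin{prop}\label{prop:cont}
Every $u\in W^{1,2}_\loc(X^\circ)$ with $|\partial u|\leq1$ has a representative which is continuous on $X$. These representatives form an equicontinuous family.
\end{prop}

\begin{proof}
Apply \eqref{eq:vol} to $\rho=|u-t|$ with $r=1$, and let $|t|\to\infty$. Since $m(U)<\infty$, this shows that $u$ is essentially bounded on $U'$.

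Let $a\leq b$ be the essential lower and upper limits of $u$ at $x\in U'$, and suppose that $a<b$. Take $\rho_1=(u-a)_+$, $\rho_2=(b-u)_+$ and $r=\min(1,(b-a)/4)$. Let $f$ be given by Lemma \ref{lem:peak} and $f'$ by Lemma \ref{lem:sep}. Lemma \ref{lem:point} applies at $x$ with both $\rho_1$ and $\rho_2$. Therefore
$$1=|f|_k(x)\leq|f'-f|_k(x)+|f'|_k(x)\leq C_jk^{C-j/2},$$
where $C$ is independent of $j$. Taking $j>2C$ and $k\to\infty$ gives a contradiction. Thus $u$ has an essential limit at every point, and this limit is a continuous representative.

If equicontinuity fails at $x$, there are $r\in(0,1]$, points $y_i\to x$, and continuous $u_i$ with
$$|\partial u_i|\leq1,\qquad0\leq u_i\leq2r,\qquad u_i(x)=0,\qquad u_i(y_i)=2r.$$
The function $\sup_iu_i$ satisfies the same gradient bound. Its continuous representative $u$ dominates every $u_i$, so $u(x)\geq2r$. Let $U$ be any chart centered at $x$. We apply \eqref{eq:vol} to $\max_{i\leq j}u_i$ and let $j\to\infty$. This gives $m(U\cap\{u\leq r\})>0$. As $U$ can be arbitrarily small, $u(x)\leq r$, a contradiction.
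\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Part (1) is Lemma \ref{lem:klt}.

By Proposition \ref{prop:cont} and connectedness, $d_\omega$ is finite and continuous. Smooth compactly supported functions have bounded gradient. They show that small $d_\omega$-balls lie in any given neighborhood of their center, and that $d_\omega(x,y)\geq c|z(x)-z(y)|$ locally. So $d_\omega$ induces the topology of $X$. Also $2|\partial d_\omega(x,\cdot)|^2\leq1$, because the supremum in \eqref{eq:dist} can be taken over a countable family.

Suppose that $\omega$ is a continuous metric on $X^\circ\setminus Z$, with $Z$ analytic, and let $d$ be its Riemannian distance. Clearly $d_\omega\leq d$ there. The functions $\min(d(x,\cdot),R)$ lie in $W^{1,2}_\loc(X^\circ)$, since analytic subsets are removable for the Euclidean $W^{1,2}$ space. By Proposition \ref{prop:cont} they are admissible in \eqref{eq:dist}, so $d\leq d_\omega$. This proves (2).

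For (3), let $\ell=\dim_{\mathbb C}S$. The lower bound $2\ell$ follows from $d_\omega\geq c|z(x)-z(y)|$. For the upper bound, take a chart $U$ centered on $S$ and a small neighborhood $U'$ of the center. We need the following fact. For each $C_0$ and all $k\geq1$, there is a space of functions on $S\cap U'$, of dimension at most $Ck^\ell$, which approximates within $e^{-C_0k}$ every holomorphic $f$ on $U$ with $\|f\|_k\leq e^{C_0k}$.

Indeed, a neighborhood of the center in $S$ is finite over a polydisc in $\mathbb C^\ell$. By coherence and the open mapping theorem, over a smaller polydisc we can write $f|_S=\sum e_ia_i$. Here the $e_i$ are finitely many fixed functions, and the $a_i$ are holomorphic functions on the polydisc bounded by $e^{Ck}$. Truncating their Taylor series at degree $C'k$ proves the fact.

Let $S_K$ be the set of $x\in S\cap U'$ for which Lemma \ref{lem:peak} holds with $C_x=K$. Then $S\cap U'=\bigcup_{K\in\mathbb N}S_K$. Fix $K$ and $\epsilon>0$. Let $r$ be small, put $k=r^{-2-\epsilon}$, and let $x_1,\dots,x_M\in S_K$ be $4r$-separated. By \eqref{eq:vol}, $M\leq Cr^{-2\gamma}$.

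Apply Lemma \ref{lem:sep} to the peak function at $x_a$, with $\rho_1=d_\omega(x_a,\cdot)$ and $\rho_2=\min_{b\neq a}d_\omega(x_b,\cdot)$. Since $r\sqrt k=r^{-\epsilon/2}$, a large fixed $j$ and Lemma \ref{lem:point} give holomorphic functions $f_a$ with $\|f_a\|_k\leq Ck^C$ and
$$\left|f_a(x_b)e^{-k\varphi(x_b)/2}-\delta_{ab}\right|\leq r^{2\gamma+1}\leq\frac1{4M}.$$
This matrix remains invertible when each $f_a$ is replaced by its approximation, provided $C_0$ is large. Hence $M\leq Ck^\ell=Cr^{-(2+\epsilon)\ell}$. So each $S_K$ has Hausdorff dimension at most $2\ell$, and so does $S$.
\end{proof}

\section{Linear estimates}\label{sec:lin}

In this section we extend Bochner's inequality across all the singularities of $X$ and $\omega$.

\begin{prop}\label{prop:boch}
Let $u\in\cH_\loc$ satisfy $\Delta u=f$ weakly, with $f\in\cH_\loc$. Then $q=|\partial u|$ lies in $\cH_\loc$, and weakly on $X$
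\begin{equation}\label{eq:kato}
\Delta q\geq\frac\lambda2q+\frac{\ip uf}q,
\end{equation}
where the last term is zero on $\{q=0\}$. If $q$ is locally bounded, then also
\begin{equation}\label{eq:boch}
\Delta q^2\geq\frac{f^2}n+\lambda q^2+2\ip uf
\end{equation}
weakly on $X$.
\end{prop}

We first explain how to approximate $u$. Let $U$ be a chart, and let $W\subset U\cap X^\circ$ be the complement of a nowhere dense, possibly empty, analytic subset defined near $\overline U$. Suppose that the open sets $\Omega_k\Subset W$ exhaust $W$, and that $\omega_k$ are smooth K\"ahler metrics near $\overline\Omega_k$ with
\begin{equation}\label{eq:conv}
\omega_k\geq c'\theta,\qquad\omega_k\to\omega\text{ a.e.},\qquad m_k\leq C_Km\text{ on each compact }K\subset W.
\end{equation}
To compare functions or $1$-forms on different $\Omega_k$, we take their components in unitary frames for $\omega_k$ which converge almost everywhere. We multiply by $(dm_k/dm)^{1/2}$ and extend by zero. \emph{Strong} and \emph{weak} convergence refer to the resulting elements of $L^2(m)$.

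\begin{lemma}\label{lem:approx}
Let $u\in\cH$ have compact support in $U$, with $\Delta u=f\in L^2$. There are $u_k\in C^\infty(\Omega_k)$ such that $u_k$, $\partial u_k$ and $f_k=\Delta_{\omega_k}u_k$ converge strongly to $u$, $\partial u$ and $f$ on every $U'\Subset U$. If $f\in\cH_\loc$ near a compact set $K\subset W$, we can also arrange that $\partial f_k\to\partial f$ strongly on $K$.
\end{lemma}

\begin{proof}
Let $P=1+(R^2-|z|^2)^{-2}$ and $F=Pu-f$. By dominated convergence, a fixed function in $C_c^\infty(W)$ converges strongly to itself, together with its gradient. Lemma \ref{lem:dense} and a diagonal argument therefore give $F_k\in C_c^\infty(\Omega_k)$ converging strongly to $F$. In the second case we can also require $\partial F_k\to\partial F$ strongly on $K$. Solve $(P-\Delta_{\omega_k})u_k=F_k$ in $W^{1,2}_0(\Omega_k)$. Then
\begin{equation}\label{eq:energy}
\int\left(Pu_k^2+|\partial u_k|^2_{\omega_k}\right)dm_k=\int F_ku_k\,dm_k.
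\end{equation}

Any weak limit $u_\infty$ satisfies $\int_U(Pu_\infty^2+|\partial u_\infty|^2)<\infty$ and $(P-\Delta)u_\infty=F$ on $W$. It lies in $\cH_\loc(U)$, because analytic subsets are removable for the Euclidean $W^{1,2}$ space. The weight $P$ allows us to cut off $u_\infty-u$ at $\partial U$ with an error tending to zero. By Lemma \ref{lem:dense}, with $h$ vanishing on $U\setminus W$, we may then use $u_\infty-u$ as a test function. This gives $u_\infty=u$.

Now \eqref{eq:energy} shows that the norms converge, so the convergence is strong. The assertions on $f_k=Pu_k-F_k$ follow.
\end{proof}

For a smooth metric and a smooth function, let $A=|\nabla\nabla u|$ and $B=|\nabla\overline\nabla u|$ be the norms of the $(2,0)$ and $(1,1)$ parts of the Hessian. Since the metric is K\"ahler, integration by parts gives two formulas with no curvature term:
\begin{align}
\int\zeta B^2&=\int\left(\zeta f^2+q^2\Delta\zeta-\langle\ddbar\zeta,i\partial u\wedge\bar\partial u\rangle\right),\label{eq:nu}\\
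\int\zeta^2B^2&\leq C_n\int\left(\zeta^2f^2+|\partial\zeta|^2q^2\right).\label{eq:B}
\end{align}
For the singular metric $\omega$ and for $u$ as in Proposition \ref{prop:boch}, the right side of \eqref{eq:nu} still defines a distribution $\nu$ on $X^\circ$.

\begin{lemma}\label{lem:nu}
$\nu$ is a positive measure, and $\nu(K\cap X^\circ)<\infty$ for every compact $K\subset X$.
\end{lemma}

\begin{proof}
After multiplying $u$ by a smooth cut-off function, we may assume that it has compact support in a chart $U$ and that $f\in L^2$. The set $U\cap X^\circ$ is covered by finitely many complements $W$ of hypersurfaces, on each of which $n$ of the functions $z_a$ are local coordinates. It suffices to work on one such $W$.

Since $W$ is Stein, it has a complete K\"ahler metric $\omega_W$. Choose $\eta_k\in C_c^\infty(W)$ with $0\leq\eta_k\leq1$ and $|\partial\eta_k|^2_{\omega_W}\leq1/k$, equal to $1$ on compact sets exhausting $W$. Let $\Omega_k\supset\operatorname{supp}\eta_k$. Let $\omega_k$ be the sum of $\omega_W/k$ and a sufficiently late term of the sequence given by Proposition \ref{prop:reg} for $\Omega_k$. Then \eqref{eq:conv} holds along a subsequence, and $|\partial\eta_k|_{\omega_k}\leq1$.

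Take $u_k$ from Lemma \ref{lem:approx}, and let $\eta\in C_c^\infty(U)$. Inequality \eqref{eq:B} with $\zeta=\eta\eta_k$ gives $\int\eta^2\eta_k^2B_k^2dm_k\leq C$. By \eqref{eq:nu} and strong convergence, $B_k^2m_k\to\nu$ as distributions on $W$. The lemma follows.
\end{proof}

The next lemma uses the fact that $X\setminus X^\circ$ has codimension at least two. Of $\omega$ it requires only positivity and bounded potentials.

\begin{lemma}\label{lem:cut}
Let $S=X\setminus X^\circ$. Suppose that $\sigma\leq-1$ is locally the restriction of an ambient quasi-psh function which is smooth outside $S$ and equals $-\infty$ on $S$. Then the total variation of $\ddbar\chi_T\wedge\omega^{n-1}$ on any compact set is $o(1/T)$.
\end{lemma}

\begin{proof}
We work locally, with $\ddbar\sigma+C\theta\geq0$, and use the products of currents in \cite[Chapter III]{D2}. We claim that the measure $\Theta=(\ddbar\sigma+C\theta)\wedge\omega^{n-1}$ puts no mass on $S$.

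The closed positive current $(\ddbar\sigma+C\theta)\wedge[X]$ has bidimension $(n-1,n-1)$, and $\dim S\leq n-2$. So it has no mass on $S$. It remains to show that if a closed positive current $\mathcal T$ has no mass on $S$, then neither does $\ddbar\varphi\wedge\mathcal T$. Choose smooth psh functions $0\leq s_j\leq1$ which vanish near $S$ and tend to $1$ outside $S$. Convex functions of $\log\sum|h_a|^2$ will do, where the $h_a$ define $S$. Both $s_j\mathcal T$ and $s_j^2\mathcal T$ converge to $\mathcal T$. Hence the positive currents $\ddbar s_j\wedge\mathcal T$ and $i\partial s_j\wedge\bar\partial s_j\wedge\mathcal T$ tend to zero locally in mass. For every test form $\zeta$, it follows that
$$\int(1-s_j)\zeta\wedge\ddbar\varphi\wedge\mathcal T=\int\varphi\,\ddbar\big((1-s_j)\zeta\big)\wedge\mathcal T\to0.$$
This proves the claim.

Let $\kappa$ be a smooth convex function which is constant near $-\infty$, with $\kappa''>0$ on $[-2,-1]$ and $\kappa(t)=t$ for $t\geq-1/2$. The functions $\sigma_T=T\kappa(\sigma/T)$ decrease to $\sigma$, so $\Theta_T=(\ddbar\sigma_T+C\theta)\wedge\omega^{n-1}$ converges weakly to $\Theta$. Differentiating $\chi_T$ and $\sigma_T$, we find
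$$T\,|\ddbar\chi_T\wedge\omega^{n-1}|\leq C1_{\{\sigma\leq-T\}}\left(\Theta+\Theta_T+\theta\wedge\omega^{n-1}\right).$$
For compact $K$ and fixed $T_0$, the set $K_0=K\cap\{\sigma\leq-T_0\}$ is compact, so $\limsup_T\Theta_T(K_0)\leq\Theta(K_0)$. Letting $T_0\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boch}]
First consider a smooth function and a smooth metric with Ricci curvature at least $\lambda-V$. Put $Q=q^2$ and $\mathcal R=(\lambda-V)Q+2\ip uf$. We have
$$\Delta Q\geq A^2+B^2+\mathcal R,\qquad|\partial Q|\leq q(A+B),\qquad B^2\geq f^2/n.$$
These imply, for $\epsilon>0$,
\begin{equation}\label{eq:two}
\Delta Q\geq\frac{f^2}n+\mathcal R,\qquad\Delta\sqrt{Q+\epsilon}\geq\frac{\mathcal R}{2\sqrt{Q+\epsilon}}.
\end{equation}
For $L\geq1$, let $F_L=L\log(1+Q/L)$ and $t=Q/L$. Using $2tAB\leq A^2/2+2t^2B^2$ and $|\partial q|^2\leq(A^2+B^2)/2$, we also get
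\begin{equation}\label{eq:log}
\Delta F_L\geq\frac{A^2+B^2-2tAB}{(1+t)^2}-|\mathcal R|\geq\frac{|\partial q|^2}{(1+Q/L)^2}-2B^2-|\mathcal R|.
\end{equation}

Next we pass to the limit on $X^\circ$. Take a coordinate ball as $U=W$, and cut off $u$ outside a neighborhood of a smaller closed ball $K$. Let $\omega_k$ and $u_k$ be given by Proposition \ref{prop:reg} and Lemma \ref{lem:approx}. For smooth $\zeta$ supported in $K$, Bochner's inequality and \eqref{eq:form} give
$$\int\zeta^2(A_k^2+B_k^2)dm_k\leq C+\int V_k(\zeta q_k)^2dm_k\leq C+\epsilon_k\left(C+\int\zeta^2(A_k^2+B_k^2)dm_k\right).$$
So the left side is bounded, and $\int V_k\zeta^2Q_kdm_k\to0$. It follows that $q\in\cH_\loc(X^\circ)$.

We now use strong convergence, and lower semicontinuity for the term containing $|\partial q|^2$. The inequalities \eqref{eq:two} and \eqref{eq:log} pass to the limit as distributions on $X^\circ$, in the sense of \eqref{eq:distr}. In the limit $V=0$, and $B^2m$ is replaced by $\nu$.

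Finally, let $U$ be a chart at a singular point and let $\eta\in C_c^\infty(U)$. Take $\sigma=\log\sum|h_a|^2-C$, where the $h_a$ define the singular set. We test \eqref{eq:log} with $\eta^2\chi_T$ and use Lemma \ref{lem:nu} and $F_L\leq Q$. This gives
\begin{equation}\label{eq:flux}
\int\frac{\eta^2\chi_T|\partial q|^2}{(1+Q/L)^2}\leq C+C\int_{\operatorname{supp}\eta}F_L\left(|\partial\chi_T|+|\Delta\chi_T|\right),
\end{equation}
with $C$ independent of $L$ and $T$.

Fix $L$ and let $T\to\infty$. Since $F_L\leq\sqrt L\,q$, the term with $|\partial\chi_T|$ tends to zero by Lemma \ref{lem:dense}. We split the other term into two parts. On $\{q\leq e^{2T}\}$ we have $F_L\leq C_LT$, so this part tends to zero by Lemma \ref{lem:cut}. On $\{q>e^{2T}\}$, the bound $\omega\geq c\theta$ gives $|\Delta\chi_T|\leq Ce^{2T}\leq Cq$. So this part is at most $C_L\int_{\operatorname{supp}\eta\cap\{\sigma\leq-T\}}Q$, which also tends to zero.

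Letting $L\to\infty$ in \eqref{eq:flux}, we get $\int\eta^2|\partial q|^2\leq C$. Thus $q\in\cH_\loc(X)$, and $Q\in\cH_\loc(X)$ if $q$ is locally bounded. Now \eqref{eq:kato} and \eqref{eq:boch} follow from \eqref{eq:two} and the criterion \eqref{eq:distr}.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}: the RCD property}\label{sec:rcd}

Assume (1) of Theorem \ref{thm:main1}. By Lemma \ref{lem:dense}, the form $\mathcal E(u)=2\int|\partial u|^2$ on the closure of $C_c^\infty(X^\circ)$ is a regular, strongly local Dirichlet form on $X$ with intrinsic distance $d_\omega$. Since $d_\omega$ induces the topology, it is a length distance \cite{St}. It is complete and $X$ is locally compact, so closed balls are compact. The cut-off functions
$$\eta_R=\min\left(1,(2-d_\omega(x_0,\cdot)/R)_+\right)$$
then show that the domain of $\mathcal E$ is all of $\cH$.

We use the following criterion of \cite[Theorem 3.17 and Corollary 4.18]{AGS} and \cite{EKS}. Consider a strongly local Dirichlet form with a carr\'e du champ, whose intrinsic distance is proper and induces the topology. Suppose that
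\begin{enumerate}
\item[(a)] functions with bounded gradient have continuous representatives,
\item[(b)] the Bakry--\'Emery condition $\mathrm{BE}(\lambda,2n)$ holds,
\item[(c)] the volume of balls grows at most like $e^{CR^2}$.
\end{enumerate}
Then $\mathcal E$ is twice the Cheeger energy and the space is $\RCD^*(\lambda,2n)$. This is equivalent to $\RCD(\lambda,2n)$ by \cite{CM, Li}. Condition (a) is Proposition \ref{prop:cont}. The next two lemmas give (b) and (c).

\begin{lemma}
Let $u\in\cH$ with $f=\Delta u\in\cH$, and let $0\leq\zeta\in\cH\cap L^\infty$ with $\Delta\zeta\in L^2\cap L^\infty$. Then
\begin{equation}\label{eq:BE}
\int|\partial u|^2\Delta\zeta\geq\int\zeta\left(\frac{f^2}n+\lambda|\partial u|^2+2\ip uf\right).
\end{equation}
This is the condition $\mathrm{BE}(\lambda,2n)$ for the operator $2\Delta$.
\end{lemma}

\begin{proof}
Let $\alpha=1+|\lambda|$, and write $u=(\alpha-\Delta)^{-1}F$ with $F\in\cH$. Both sides of \eqref{eq:BE} are continuous in $F\in\cH$, so we may assume that $F\in C_c^\infty(X^\circ)$. Then \eqref{eq:kato} gives $\Delta q\geq q-|\partial F|$. Testing with $\eta_R^2q$ shows that $q\in\cH$. Testing with $\eta_R^2(q-K)_+$, where $K=\|\partial F\|_\infty$, gives
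$$\int\eta_R^2(q-K)_+^2\leq\int|\partial\eta_R|^2(q-K)_+^2\to0.$$
So $q\leq K$ and $q^2\in\cH$. We can now test \eqref{eq:boch} with $\eta_R\zeta$ and let $R\to\infty$.
\end{proof}

\begin{lemma}
There is $C$ such that $m(B(x_0,R))\leq Ce^{CR}$ for all $R$.
\end{lemma}

\begin{proof}
We use an integral version of the Cheng--Yau gradient estimate. Fix a nonzero $0\leq\zeta\in C_c^\infty(X^\circ)$. The map $\cH\to L^2(\zeta m)$ is compact, by Lemma \ref{lem:sob} and the Euclidean Rellich theorem. So $\int\zeta u^2$ has a maximizer $u\geq0$ on the unit sphere of $\cH$. It satisfies $\Delta u=au$, where $a=1-C_0\zeta$ for a constant $C_0$. By \eqref{eq:kato}, $\Delta(q+u)\geq-C(q+u)$. Hence $u$ and $q$ are locally bounded by \eqref{eq:mv}.

For $\epsilon>0$, put $w=\log(u+\epsilon)$, $P=|\partial w|^2$ and $t=u/(u+\epsilon)$. Then $\Delta w=at-P\in\cH_\loc$ and $|\partial t|\leq\sqrt P$. By \eqref{eq:boch},
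$$\Delta P+2\ip wP\geq\frac{(P-at)^2}n-C(P+\sqrt P).$$
The right side is at least $P^2/(2n)$ where $P>K$, for some $K\geq1$ independent of $\epsilon$. Let $p=(P-K)_+$. Testing with $e^{2w}\eta_R^6p$ gives
$$\int e^{2w}\eta_R^6p^3\leq18n\int e^{2w}\eta_R^4|\partial\eta_R|^2p^2.$$
On $\{P>K\}$ we have $e^{2w}=q^2/P\leq q^2$. By H\"older's inequality, the left side is at most $CR^{-6}\int q^2$. Letting $R\to\infty$, we get $P\leq K$.

Thus $\log(u+\epsilon)$ is Lipschitz, uniformly in $\epsilon$. Hence $u\geq ce^{-Cd_\omega(x_0,\cdot)}$, and the lemma follows because $u\in L^2$.
\end{proof}

We have shown that $\omega$ induces an $\RCD(\lambda,2n)$ structure. It remains to prove that this structure is non-collapsed.

In a coordinate ball of $X^\circ$, the $2n$ real coordinates are harmonic and locally Lipschitz. Almost every $x$ is a Lebesgue point of the Gram matrix of their gradients with respect to $(d_\omega,m)$. Almost every $x$ is also a Euclidean Lebesgue point of the density of $m$. At a point with both properties, make a linear change of coordinates so that the Gram matrix is the identity at $x$. The density of $m$ with respect to Lebesgue measure is then $1$ at $x$.

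On any tangent cone at $x$, the rescaled coordinates subconverge to $2n$ harmonic functions with orthonormal gradients. By the splitting theorem they define an isometry onto $\mathbb R^{2n}$; see \cite{BPS}. So $|y-x|/d_\omega(x,y)\to1$ as $y\to x$, and the volume density of $(X,d_\omega,m)$ at $x$ equals $1$. An $\RCD(\lambda,2n)$ space whose volume density is $1$ almost everywhere is non-collapsed \cite{DG}. This completes the proof that (1) implies (2), and of the last assertion of Theorem \ref{thm:main1}.

\section{Proof of Theorem \ref{thm:main1}: the converse}

Suppose that $\omega$ induces an $\RCD(\lambda,2n)$ structure. The proof of \eqref{eq:cacc} did not use strict positivity. Applying it to $\sigma=\log|h|^2-C$, we see that the functions $z_a$ of a local embedding are locally in $W^{1,2}(X,d_\omega,m)$. They are harmonic, because $\omega^{n-1}$ is closed and $C_c^\infty(X^\circ)$ is dense. Harmonic functions on such an RCD space are locally Lipschitz \cite{J}. So $\tr_\omega\theta$ is locally bounded and $\omega$ is a K\"ahler current. In particular, $W^{1,2}(X,d_\omega,m)\subset\cH$, with the same gradients.

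Fix a coordinate ball in $X^\circ$. We use the second order calculus of \cite{Sa} and \cite[Theorem 3.3.8]{Gi}. For Lipschitz harmonic functions, it gives the following.
\begin{enumerate}
\item[(i)] The inner products of their gradients are locally in $W^{1,2}\cap L^\infty$. Their Laplacians are measures which do not charge sets of capacity zero.
\item[(ii)] Their Hessians are given by the usual Koszul formula.
\item[(iii)] Bochner's inequality holds with the full Hessian term.
\end{enumerate}
By (i), the functions $g^{a\bar b}$ and $D=(\det g)^{-1}$ are locally bounded Sobolev functions. On each set $\{D>\delta\}$, the matrix $g_{a\bar b}$ agrees with a locally bounded Sobolev matrix. So its derivatives are defined almost everywhere.

The closedness of $\omega^{n-1}$ and of $\omega^{n-2}$ means that, as distributions,
$$\partial_{\bar l}\left(\det g\cdot g^{a\bar l}\right)=0,\qquad\partial_{\bar l}\left(\det g\cdot(g^{a\bar l}g^{c\bar b}-g^{c\bar l}g^{a\bar b})\right)=0.$$
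By density, the first equation can be tested with $\zeta g^{c\bar b}$, for smooth compactly supported $\zeta$. Comparing with the second equation gives $g^{a\bar l}\partial_{\bar l}g^{c\bar b}=g^{c\bar l}\partial_{\bar l}g^{a\bar b}$. Equivalently, the K\"ahler identities
\begin{equation}\label{eq:kahler}
\partial_{\bar l}g_{j\bar k}=\partial_{\bar k}g_{j\bar l},\qquad\partial_lg_{j\bar k}=\partial_jg_{l\bar k}
\end{equation}
hold almost everywhere. By (ii), the Hessian of $z_a$ is therefore $-\Gamma^a_{jk}dz_j\otimes dz_k$, where $\Gamma^a_{jk}=g^{a\bar l}\partial_jg_{k\bar l}$. We apply (iii) to the real and imaginary parts of all complex linear functions. This gives an inequality of Hermitian matrices of measures,
\begin{equation}\label{eq:matrix}
\Delta g^{a\bar b}-g^{j\bar l}g^{k\bar q}\,\Gamma^a_{jk}\overline{\Gamma^b_{lq}}\;m\geq\lambda g^{a\bar b}\,m.
\end{equation}

Let $w\geq0$ be a bounded function in $W^{1,2}(X,d_\omega,m)$, with compact support in the ball, which vanishes on $\{D\leq\delta\}$ for some $\delta>0$. We test \eqref{eq:matrix} with the semipositive matrix $wDg_{a\bar1}g_{1\bar b}$. Since $\partial_jg^{a\bar b}=-\Gamma^a_{jk}g^{k\bar b}$, the Laplacian term becomes
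$$\int g^{j\bar l}\,\Gamma^a_{jk}\,g^{k\bar b}\,\partial_{\bar l}\left(wDg_{a\bar1}g_{1\bar b}\right)\det g\,dV.$$
The part where the derivative falls on $g_{1\bar b}$ cancels the Hessian term. Put $P^{j\bar l}=wg^{j\bar l}$. By \eqref{eq:kahler}, $\partial_{\bar l}(\det g\cdot g^{j\bar l})=0$ almost everywhere, so what remains is
$$I=\int\Gamma^a_{j1}\,\partial_{\bar l}\left(P^{j\bar l}g_{a\bar1}\right)dV=\int\left(\partial_{\bar l}P^{j\bar l}\,\partial_1g_{j\bar1}+P^{j\bar l}\,\Gamma^a_{j1}\,\partial_{\bar l}g_{a\bar1}\right)dV.$$

In the integral of a product of first derivatives of two $W^{1,2}$ functions, one of them compactly supported, the two derivatives may be exchanged. Here $P$ and its derivatives vanish almost everywhere on $\{D\leq\delta\}$, so we may treat $g$ as a $W^{1,2}$ function. Two exchanges and \eqref{eq:kahler} give
$$\int\partial_{\bar l}P^{j\bar l}\,\partial_1g_{j\bar1}\,dV=\int\partial_1P^{j\bar l}\,\partial_{\bar1}g_{j\bar l}\,dV=\int\partial_{\bar1}P^{j\bar l}\,\partial_1g_{j\bar l}\,dV.$$
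Also $w\,\partial_{\bar1}g^{j\bar l}\,\partial_1g_{j\bar l}=-P^{j\bar l}\Gamma^a_{j1}\partial_{\bar l}g_{a\bar1}$. Hence \eqref{eq:matrix} becomes
$$I=\int\partial_{\bar1}w\,\partial_1\log\det g\,dV\geq\lambda\int wg_{1\bar1}\,dV=-\lambda\int\partial_{\bar1}w\,\partial_1\varphi\,dV.$$

Let $\psi=-\log\det g-\lambda\varphi$, which is locally bounded above. Let $\kappa$ be smooth, convex and constant near $-\infty$, and let $0\leq\zeta\in C_c^\infty$. By \eqref{eq:cacc} and smooth approximation, $\varphi$ is locally in $W^{1,2}(X,d_\omega,m)$. So we may take $w=\zeta\kappa'(\psi)$, and we obtain
$$\int\kappa(\psi)\,\zeta_{1\bar1}\,dV\geq\int\zeta\kappa''(\psi)|\partial_1\psi|^2dV\geq0.$$
The same holds in every complex direction, so $\kappa(\psi)$ agrees almost everywhere with a psh function. Letting $\kappa$ decrease to the identity, we conclude that $\psi$ does too. Thus $\ric(\omega)\geq\lambda\omega$, and Theorem \ref{thm:main1} is proved.

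\section{Schwarz lemma and the proof of Theorem \ref{thm:main3}}

In this section $X$ is compact, and $\omega=\theta_X+\ddbar\varphi$ is as in part (1) of Theorem \ref{thm:main3}. We do not assume that $\omega$ is a K\"ahler current. On klt pairs, the K\"ahler current property was studied in \cite{CCHSTT}.

Let the functions $h_a$ locally generate the ideal of $X\setminus X^\circ$. Gluing the functions $\log\sum|h_a|^2$ by regularized maxima gives a global $\sigma\leq-1$ as in Lemma \ref{lem:cut}, which differs from each of them by a locally bounded function. We first prove a weak estimate, by the usual barrier argument of Tsuji and P\u aun.

\begin{lemma}\label{lem:weak}
There are $c,C>0$ such that $\omega\geq ce^{C\sigma}\theta_X$ on $X^\circ$.
\end{lemma}

\begin{proof}
Let $\pi:Y\to X$ be a projective log resolution which is an isomorphism over $X^\circ$, with exceptional divisor $E=\bigcup E_i$. Choose $\sigma_Y=\sum a_i\log|s_{E_i}|^2\leq0$, with $a_i>0$, so that $\theta_Y=\pi^*\theta_X+\ddbar\sigma_Y$ extends from $Y\setminus E$ to a K\"ahler metric on $Y$. Let $\alpha=1+|\lambda|$, and write
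$$\omega^n=e^{\alpha\varphi+M\sigma_Y-\psi}\theta_Y^n.$$

We claim that $\psi$ is quasi-psh on $Y$ for large $M$. The psh function $v$ in \eqref{eq:v} was defined without using strict positivity. Let $J$ be the Jacobian of the projection composed with $\pi$. Then $v\circ\pi-\log|J|^2$ is psh outside $E$. Factor $J=J_1J_2$ locally, where $J_1$ vanishes only on $E$ and $J_2$ vanishes on no component of $E$. The function $v\circ\pi-\log|J_2|^2$ is psh outside $E\cap\{J_2=0\}$. This set has codimension two, so the function extends. Up to a smooth function,
$$\psi=(\alpha+\lambda)\varphi+(v\circ\pi-\log|J_2|^2)+(M\sigma_Y-\log|J_1|^2),$$
which proves the claim. By \cite{GZ}, $e^{M\sigma_Y-\psi}\in L^p(Y)$ for some $p>1$.

Choose smooth $\psi_j\downarrow\psi$ and $\sigma_j\downarrow\sigma_Y$ whose complex Hessians are at least $-C\theta_Y$. We let $\sigma_j$ converge so fast that $e^{M\sigma_j-\psi_j}\to e^{M\sigma_Y-\psi}$ in $L^p$. By the Aubin--Yau theorem, we can solve
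$$\omega_j^n=e^{\alpha\varphi_j+M\sigma_j-\psi_j}\theta_Y^n,\qquad\omega_j=\pi^*\theta_X+j^{-1}\theta_Y+\ddbar\varphi_j.$$
By the uniform estimate, stability and uniqueness for these equations \cite{EGZ, DP}, the $\varphi_j$ are uniformly bounded and converge to $\varphi$ in $L^1$.

We have $\ric(\omega_j)\geq-\alpha\omega_j-(C\theta_Y+M\ddbar\sigma_j)$, where the form in parentheses is nonnegative. Let $S_j=\tr_{\omega_j}\theta_Y$. The Chern--Lu inequality and the definition of $\theta_Y$ give, on $Y\setminus E$,
$$\Delta_{\omega_j}(\log S_j+M\sigma_j)\geq-\alpha-C_0S_j,\qquad\Delta_{\omega_j}(\sigma_Y-\varphi_j)\geq S_j-n.$$
The function $\log S_j+M\sigma_j+(C_0+1)(\sigma_Y-\varphi_j)$ attains its maximum outside $E$, and $S_j\leq C$ at that point. Hence $\log S_j\leq C-C\sigma_Y\leq-C'\sigma$. The lemma follows by letting $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
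By Lemma \ref{lem:weak}, $\omega$ is a K\"ahler current on $X^\circ$. So Proposition \ref{prop:reg} applies on small balls in $X^\circ$. We write its metrics as $\omega_k=\theta_X+\ddbar\varphi_k$, with $\varphi_k\to\varphi$ uniformly.

The bisectional curvature of $\theta_X$ on $X^\circ$ is bounded above, since $\theta_X$ is locally induced from an ambient metric. Put $S_k=\tr_{\omega_k}\theta_X$. By the Chern--Lu inequality there are $C_1,C_2$, independent of the ball and of $k$, such that $\Phi_k=\log S_k-C_1\varphi_k$ satisfies
$$\Delta_{\omega_k}\Phi_k\geq S_k-C_2-V_k.$$
Choose $K$, depending only on these constants and $\|\varphi\|_\infty$, such that $\Phi_k\geq K$ implies $S_k\geq C_2+1$ for large $k$. Let $\kappa$ be smooth and convex, with $\kappa=0$ on $(-\infty,K]$ and $0<\kappa'\leq1$ on $(K,\infty)$. Then $\Delta_{\omega_k}\kappa(\Phi_k)\geq\kappa'(\Phi_k)-V_k$.

Let $\Phi=\log\tr_\omega\theta_X-C_1\varphi$. By dominated convergence and \eqref{eq:form}, we get $\Delta\kappa(\Phi)\geq\kappa'(\Phi)$ as distributions on $X^\circ$. Lemma \ref{lem:weak} gives $\kappa(\Phi)\leq CT$ on the support of $\chi_T$. By Lemma \ref{lem:cut},
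$$\int\chi_T\,\kappa'(\Phi)\leq\int\kappa(\Phi)\Delta\chi_T\leq CT\int|\Delta\chi_T|\to0.$$
So $\Phi\leq K$ almost everywhere, and $\omega\geq c\theta_X$. The rest of (1) follows from Theorems \ref{thm:main1} and \ref{thm:main2}.

In (2), necessity follows from (1) and Theorem \ref{thm:main2}. Conversely, suppose that $X$ is of klt type. There are a finite cover $\{U_a\}$ and an integer $l$ such that on each $U_a$ some section $\tau$ of $-lK_X$ has $|\tau|^{-2/l}$ locally integrable. We may assume that $\mathcal O(-lK_X)$ has finitely many generators $\tau_{a,j}$ on $U_a$. The measures
$$\mu_a=\Big(\sum_j|\tau_{a,j}|^2\Big)^{-1/l}$$
have locally finite mass, satisfy $-\ddbar\log\mu_a\geq0$ on $X^\circ$, and are locally comparable on overlaps.

Shrink the cover slightly. Let $\mu$ be a regularized minimum of the measures $e^{\rho_a}\mu_a$, taken on the logarithmic scale. Here the $\rho_a\geq0$ are smooth, vanish on a smaller cover, and are sufficiently large near $\partial U_a$. Then $-\ddbar\log\mu\geq-\alpha\theta_X$ for some $\alpha>0$. On a log resolution $\mu$ has integrable monomial singularities, so its density is in $L^p$ for some $p>1$. By \cite{EGZ}, the equation
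$$(\theta_X+\ddbar\varphi)^n=e^{\alpha\varphi}\mu$$
has a bounded $\theta_X$-psh solution. The current $\omega=\theta_X+\ddbar\varphi$ satisfies $\ric(\omega)\geq-\alpha\omega$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} Ambrosio, L., Gigli, N. and Savar\'e, G. {\em Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015), 339--404

\bibitem{BCLS} Bakry, D., Coulhon, T., Ledoux, M. and Saloff-Coste, L. {\em Sobolev inequalities in disguise}, Indiana Univ. Math. J. 44 (1995), 1033--1074

\bibitem{Be} Berman, R. {\em From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019), 365--394

\bibitem{Bl} B\l ocki, Z. {\em On the regularity of the complex Monge--Amp\`ere operator}, Contemp. Math. 222 (1999), 181--189

\bibitem{BPS} Bru\`e, E., Pasqualetto, E. and Semola, D. {\em Rectifiability of $\RCD(K,N)$ spaces via $\delta$-splitting maps}, Ann. Fenn. Math. 46 (2021), 465--482

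\bibitem{CKNS} Caffarelli, L., Kohn, J.J., Nirenberg, L. and Spruck, J. {\em The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985), 209--252

\bibitem{CM} Cavalletti, F. and Milman, E. {\em The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021), 1--137

\bibitem{CCHSTT} Chen, Y., Chiu, S.-K., Hallgren, M., Sz\'ekelyhidi, G., T\^o, T.D. and Tong, F. {\em On K\"ahler--Einstein currents}, arXiv:2502.09825

\bibitem{CY} Cheng, S.-Y. and Yau, S.-T. {\em On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544

\bibitem{dBS} de Borbon, M. and Spotti, C. {\em SNC K\"ahler--Einstein metrics and RCD spaces}, arXiv:2601.18741

\bibitem{DG} De Philippis, G. and Gigli, N. {\em Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018), 613--650

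\bibitem{D1} Demailly, J.-P. {\em Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511

\bibitem{D2} Demailly, J.-P. {\em Complex analytic and differential geometry}, online book, 2012

\bibitem{DP} Demailly, J.-P. and Pali, N. {\em Degenerate complex Monge--Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010), 357--405

\bibitem{DS} Donaldson, S. and Sun, S. {\em Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014), 63--106

\bibitem{EKS} Erbar, M., Kuwada, K. and Sturm, K.-T. {\em On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015), 993--1071

\bibitem{EGZ} Eyssidieux, P., Guedj, V. and Zeriahi, A. {\em Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009), 607--639

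\bibitem{FGS} Fu, X., Guo, B. and Song, J. {\em RCD structures on singular K\"ahler spaces of complex dimension three}, arXiv:2503.08865

\bibitem{FS} Fu, X. and Song, J. {\em Twisted K\"ahler--Einstein metrics and orbifold fundamental groups for log canonical pair}, arXiv:2612.04996

\bibitem{Gi} Gigli, N. {\em Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018), no. 1196

\bibitem{GZ} Guan, Q. and Zhou, X. {\em A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015), 605--616

\bibitem{GKZ} Guedj, V., Ko\l odziej, S. and Zeriahi, A. {\em H\"older continuous solutions to Monge--Amp\`ere equations}, Bull. Lond. Math. Soc. 40 (2008), 1070--1080

\bibitem{GPSS} Guo, B., Phong, D.H., Song, J. and Sturm, J. {\em Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221

\bibitem{GS} Guo, B. and Song, J. {\em Nash entropy, Calabi energy and geometric regularization of singular K\"ahler metrics}, arXiv:2502.02041

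\bibitem{GSS1} Guo, B., Song, J. and Sturm, J. {\em Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986

\bibitem{GSS2} Guo, B., Song, J. and Sturm, J. {\em Geometric stability for complex Monge--Amp\`ere equations}, arXiv:2609.28978

\bibitem{GSS3} Guo, B., Song, J. and Sturm, J. {\em Geometric H\"older estimates for complex Monge--Amp\`ere equations}, arXiv:2609.28982

\bibitem{HS} Hallgren, M. and Sz\'ekelyhidi, G. {\em Remarks on singular K\"ahler--Einstein metrics}, arXiv:2505.01943

\bibitem{J} Jiang, R. {\em Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014), 1373--1394

\bibitem{K1} Ko\l odziej, S. {\em The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998), 69--117

\bibitem{K2} Ko\l odziej, S. {\em The Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003), 667--686

\bibitem{Li} Li, Z. {\em The globalization theorem for $\mathrm{CD}(K,N)$ on locally finite spaces}, Ann. Mat. Pura Appl. 203 (2024), 49--70

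\bibitem{OT} Ohsawa, T. and Takegoshi, K. {\em On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987), 197--204

\bibitem{Sa} Savar\'e, G. {\em Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014), 1641--1661

\bibitem{St} Stollmann, P. {\em A dual characterization of length spaces with application to Dirichlet metric spaces}, Studia Math. 198 (2010), 221--233

\bibitem{Sz} Sz\'ekelyhidi, G. {\em Singular K\"ahler--Einstein metrics and RCD spaces}, arXiv:2408.10747

\end{thebibliography}
\end{document}
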